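\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}[1]{\mathbb{P}\left( #1 \right)}

\usepackage[paper=a4paper, left=1.3in, right=1.3in, top=1.2in, bottom=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{center}
\begin{large}
MARKOV TYPE DOES NOT IMPLY POWER TYPE SMOOTHNESS
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{footnotesize}
\begin{center}
\parbox{0.75\textwidth}{
\noindent\textbf{Abstract.}
Naor, Peres, Schramm and Sheffield proved (2006) that every $p$-smooth Banach space has Markov type $p$ in the sense of Ball. We show that the converse is false for every $1<p\leq 2$, and by an arbitrarily wide margin: for each $q>1$ there is a separable reflexive Banach space of Markov type $2$ with no equivalent $q$-smooth norm. The proof uses a proxy for tail probabilities similar in form to one which Bednorz and Tkocz devised for sums of independent symmetric random vectors.
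}
\end{center}
\end{footnotesize}

\bigskip

\section{Introduction}

The Ribe programme seeks to express local properties of Banach spaces in terms of distances alone (see the surveys \cite{Ball2,Naor}). For example, Rademacher type coincides with Enflo type \cite{IHV}, and uniform convexity of power type corresponds to Markov convexity \cite{LNP,MN}. For uniform smoothness of power type, the classical candidate is the notion of \emph{Markov type}, introduced by Ball \cite{Ball}. The purpose of this paper is to show that the two properties are different.

Throughout, $(Z_s)_{s\geq 0}$ is a stationary reversible Markov chain on a finite set $\Omega$, with transition matrix $P$. A real Banach space $E$ has \emph{Markov type} $p\in[1,2]$ if there is a constant $C$ such that for every such chain, every $f\colon\Omega\to E$ and every integer $t\geq 1$,
\[
\E\|f(Z_t)-f(Z_0)\|^p\leq C\,t\,\E\|f(Z_1)-f(Z_0)\|^p .
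\]
A norm is $q$-\emph{smooth}, $1<q\leq 2$, if $\|x+y\|+\|x-y\|\leq 2+C\|y\|^q$ for some constant $C$, all $y$ and all unit vectors $x$. By a theorem of Pisier \cite{Pis}, $E$ has an equivalent $q$-smooth norm if and only if it has \emph{martingale type} $q$, that is, there is a constant $C$ such that all $E$-valued martingales with $f_0=0$ satisfy
\begin{equation}\label{eq:mtype}
\E\|f_n\|^q\leq C\sum_{k=1}^n\E\|f_k-f_{k-1}\|^q .
\end{equation}

Ball showed that Hilbert spaces have Markov type $2$. Naor, Peres, Schramm and Sheffield \cite{NPSS} proved the first of the implications
\[
\text{martingale type } p\quad\Longrightarrow\quad\text{Markov type } p\quad\Longrightarrow\quad\text{Rademacher type } p ,
\]
and for the second one we refer to \cite{Ball,NS}. The outer two properties are far apart, since there are nonreflexive spaces of Rademacher type $2$ (James \cite{Jam2}; see also Pisier and Xu \cite{PX}). These works left the problem of locating Markov type between them, and in particular of deciding whether it characterises $p$-smoothness up to renorming. To the best of our knowledge, no space was known for which the first implication cannot be reversed. Our main result gives one.

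\begin{theorem}\label{thm:main}
For every $1<q\leq 2$ there is a separable reflexive Banach space which has Markov type $p$ for all $1\leq p\leq 2$ and admits no equivalent $q$-smooth norm.
\end{theorem}

Taking $q=p$ shows that the first implication is strict for each $1<p\leq 2$. Taking $q$ close to $1$ shows that even Markov type $2$ guarantees no fixed exponent of smoothness.

We deduce Theorem \ref{thm:main} from a statement about martingales. Call $(M_t)_{t\geq 0}$ an \emph{additive martingale} of the chain if
\[
M_t=\sum_{s=1}^t d(Z_{s-1},Z_s),\qquad\text{where}\quad\sum_{z'\in\Omega}P(z,z')\,d(z,z')=0\quad\text{for all } z\in\Omega .
\]
It turns out that these martingales can be diffusive in a space where other martingales are nearly ballistic.

\begin{theorem}\label{thm:mart}
For every $0<\alpha<1/2$ there are a separable reflexive Banach space $E$ and a constant $K$ with the following properties.
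\begin{itemize}
\item[(i)] Every $E$-valued additive martingale of a stationary reversible chain satisfies $\E\|M_t\|^2\leq Kt\,\E\|M_1\|^2$ for all $t\geq 1$.
\item[(ii)] There is an $E$-valued dyadic martingale $(f_n)$ with $f_0=0$ and $\|f_n-f_{n-1}\|\leq\sqrt2$ for all $n$, such that $\|f_n\|\geq n^{1-\alpha}$ almost surely for infinitely many $n$.
\end{itemize}
\end{theorem}

The space is explicit. As in James's tree space \cite{Jam1}, its norm is built from sums along segments of the binary tree. The martingale in (ii) walks down the tree and chooses each turn so as to agree with the sign it has just produced. To prove (i) we have to show that a reversible chain cannot imitate this behaviour along any of the exponentially many branches.

Our tool takes its clipped form from the work of Bednorz and Tkocz \cite{BT} on superstrong domination. They replace the tail probability of a sum of independent symmetric vectors by a \emph{proxy} built from the conditional expectation $\E_\varepsilon(\|\sum\varepsilon_iX_i\|-1)_+$, where the $\varepsilon_i$ are random signs. They then argue according to whether a conditional tail is large or small, and use a product bound for tails in the second case. We take the conditional expectation of the same clipped quantity, but we condition on the present state of the chain, and we do so separately for each block of the tree. This gives a random measure on the blocks. The new observation is that, up to a discount factor, this measure is a supermartingale in both directions of time. One direction bounds the total weight of the blocks where a choice of branch is made, and the other bounds the number of such choices along a single branch. We also use the forward and backward martingale decomposition of \cite{LZ,NPSS}. Working at one level and then integrating over all levels is reminiscent of \cite{DLP}.

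Theorem \ref{thm:main} has a consequence for Lipschitz maps. Ball's extension theorem \cite{Ball} says that Lipschitz maps from subsets of a space of Markov type $2$ into a Banach space with modulus of convexity of power type $2$ extend to the whole space, with a bounded loss in the Lipschitz constant. Hence this extension property does not force $2$-smoothness of the domain.

\begin{corollary}
For every $1<q\leq 2$ there is a Banach space $E$ with no equivalent $q$-smooth norm such that, for each $1<r\leq 2$, every Lipschitz map from a subset of $E$ into $L_r$ has an extension to $E$ whose Lipschitz constant is at most $C_{q,r}$ times larger.
\end{corollary}

Our constant $K$ tends to infinity as $\alpha\to 0$. We therefore make no claim about the qualitative question whether nontrivial Markov type forces superreflexivity, nor about the second implication above.

\section{Auxiliary results}

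Here we record the standard facts used in the proofs. We write $\PP_z$ and $\E_z$ for the chain started at $z$, while $\PP$ and $\E$ refer to the stationary chain. Doob's inequality gives, for a martingale $M$ and a seminorm $N$,
\begin{equation}\label{eq:Doob}
\E\max_{s\leq t}N(M_s)^2\leq 4\,\E N(M_t)^2 .
\end{equation}

Fix $t\geq 2$ and put $\beta=1-1/t$, so that $1/4\leq\beta^t\leq 1/e$. For $0\leq s\leq t$ let
\[
\F_s=\sigma(Z_0,\ldots,Z_s),\qquad \G_s=\sigma(Z_s,\ldots,Z_t).
\]
Suppose that $\rho\colon\Omega\to[0,\infty)$ satisfies $\beta P\rho\leq\rho$. Then $\beta^s\rho(Z_s)$ is a nonnegative supermartingale, and the maximal inequality yields
\begin{equation}\label{eq:forward}
\PP\Big(\max_{s\leq r\leq t}\rho(Z_r)>y\ \Big|\ \F_s\Big)\leq\frac{4\rho(Z_s)}{y},\qquad y>0 .
\end{equation}
By reversibility, $(Z_t,\ldots,Z_0)$ has the same law as $(Z_0,\ldots,Z_t)$. Therefore we also have
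\begin{equation}\label{eq:backward}
\PP\Big(\max_{0\leq r\leq s}\rho(Z_r)>y\ \Big|\ \G_s\Big)\leq\frac{4\rho(Z_s)}{y},\qquad y>0 .
\end{equation}

Finally, we need a form of the classical energy inequality for increasing processes with bounded potential (see \cite{Gar}). We include the short proof.

\begin{lemma}\label{lm:energy}
For $0\leq s\leq t$ let $c_s\geq 0$ be bounded and $\G_s$-measurable. Let $\kappa>0$ and suppose that $\E(\sum_{r\leq s}c_r\mid\G_s)\leq\kappa$ on the event $\{c_s>0\}$, for each $s$. Then $C=\sum_s c_s$ satisfies
\[
\p{C>2n\kappa}\leq 2^{-n}\,\p{C>0},\qquad n=1,2,\ldots
\]
\end{lemma}
\begin{proof}
We have $C^n\leq n!\sum_{s_1\geq\ldots\geq s_n}c_{s_1}\cdots c_{s_n}$. Conditioning successively on $\G_{s_{n-1}},\ldots,\G_{s_1}$ gives $\E C^n\leq n!\,\kappa^{n-1}\E C$. The event that $s$ is the largest index with $c_s>0$ belongs to $\G_s$, and on it $C=\sum_{r\leq s}c_r$. Hence $\E C\leq\kappa\,\p{C>0}$. Now apply Markov's inequality and $n!\leq n^n$.
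\end{proof}

\section{Proof of Theorem \ref{thm:mart}}

The first four subsections establish an inequality on a single finite tree. In the last one we construct the space and apply that inequality at every scale.

\subsection{Trees and a proxy}

Let $m=2^h$, where $h\geq 1$ is an integer. Let $V$ be a finite tree with root $o$, all of whose leaves are at distance $m$ from $o$. We write $u\leq v$ if $u$ lies on the path from $o$ to $v$, and we put $T_v=\{w\in V:\ w\geq v\}$. For $x\colon V\setminus\{o\}\to\R$ define the seminorms
\[
N_v(x)=\max\{|x(w)|:\ w\text{ is a child of }v\},\qquad
\Psi(x)=\max_{w\in V}\Big|\sum_{o<v\leq w}x(v)\Big| ,
\]
with $N_v=0$ when $v$ is a leaf. Note that $N_v\leq 2\Psi$. The Cauchy--Schwarz inequality gives $\Psi^2\leq m\sum_vN_v^2$. For additive martingales, the factor $m$ can be replaced by a power of $\log m$, at the price of a term involving a single step.

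\begin{proposition}\label{prop:tree}
Let $M$ be an additive martingale of a stationary reversible chain, with values in $\R^{V\setminus\{o\}}$. Then for all $t\geq 1$,
\[
\E\Psi(M_t)^2\leq 2^{33}h^6\sum_{v\in V}\E N_v(M_t)^2+200\,m^7\,t\,\E\Psi(M_1)^2 .
\]
\end{proposition}

The case $t=1$ is trivial, so we fix $t\geq 2$ and keep the notation of Section 2. Let $d_s=M_s-M_{s-1}$. We measure the activity at a vertex $v$ by the oscillations
\[
O_v(s,s')=\max_{s\leq r\leq r'\leq s'}N_v(M_{r'}-M_r),\qquad O_v=O_v(0,t),
\]
with the convention $O_v(0,-1)=0$. They satisfy $O_v(s,s'')\leq O_v(s,s')+O_v(s',s'')$ for $s\leq s'\leq s''$. By \eqref{eq:Doob},
\begin{equation}\label{eq:R}
R:=\sum_v\E O_v^2\leq 16\sum_v\E N_v(M_t)^2 .
\end{equation}

We shall estimate $\p{\Psi(M_t)>10\lambda}$ for a fixed $\lambda>0$. Put $a=\lambda/m$. Let $\zeta$ be independent of the chain, with $\p{\zeta\geq s}=\beta^s$ for $s=0,1,\ldots$ The proxy for the tail of $O_v$ is the function
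\[
\rho_v(z)=\E_z\Big(\frac{O_v(0,\zeta)}{a}-1\Big)_+,\qquad z\in\Omega .
\]
It vanishes if $v$ is a leaf. We set $\bar\rho=\sum_v\E\rho_v(Z_0)$. These quantities, and those defined from them below, depend on $\lambda$.

\begin{lemma}\label{lm:proxy}
For all $v\in V$ and $z\in\Omega$ we have
\[
\text{\rm(a)}\ \ \beta P\rho_v\leq\rho_v,\qquad
\text{\rm(b)}\ \ \PP_z(O_v>2a)\leq 4\rho_v(z),\qquad
\text{\rm(c)}\ \ \int_0^\infty\lambda\bar\rho\,\dd\lambda\leq 2m^2R .
\]
\end{lemma}
\begin{proof}
On $\{\zeta\geq 1\}$ we have $O_v(0,\zeta)\geq O_v(1,\zeta)$, and conditionally on this event $\zeta-1$ has the law of $\zeta$. So (a) follows from the Markov property. Part (b) holds because $\rho_v(z)\geq\p{\zeta\geq t}\PP_z(O_v>2a)$.

For (c), substitute $\lambda=ma$ to get
\[
\int_0^\infty\lambda\bar\rho\,\dd\lambda=m^2\sum_v\int_0^\infty\E\big(O_v(0,\zeta)-a\big)_+\,\dd a=\frac{m^2}{2}\sum_v\E O_v(0,\zeta)^2 .
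\]
Cover $[0,\zeta]$ by $\lceil\zeta/t\rceil$ intervals of length $t$. By subadditivity and stationarity, $\E O_v(0,\zeta)^2\leq\E\lceil\zeta/t\rceil^2\cdot\E O_v^2$. It remains to note that $\E\lceil\zeta/t\rceil^2\leq\sum_{j\geq1}(2j-1)e^{-(j-1)}<4$.
\end{proof}

We assemble the proxies into random measures on $V$,
\[
\mu_s(S)=\sum_{v\in S}\rho_v(Z_s),\qquad S\subset V,\quad 0\leq s\leq t .
\]
By Lemma \ref{lm:proxy}(a), both \eqref{eq:forward} and \eqref{eq:backward} apply to $\mu_s(S)$ for every fixed set $S$. For $y>0$ define the $(\F_s)$-stopping time
\[
\sigma_v(y)=\min\{0\leq s\leq t:\ \mu_s(T_v)>y\},
\]
which we set equal to $t+1$ if there is no such $s$. It is nondecreasing in $y$, and $\sigma_u(y)\leq\sigma_v(y)$ whenever $u\leq v$. Let
\[
\theta=m^{-2},\qquad\tau_v=\sigma_v(\theta),
\]
and call $v$ \emph{visible} if $\tau_v\leq t$. A vertex which is not a leaf belongs to $T_v$ for at most $m$ vertices $v$. Thus \eqref{eq:forward} bounds the expected number of visible vertices:
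\begin{equation}\label{eq:visible}
\sum_v\p{\tau_v\leq t}\leq\frac{4}{\theta}\sum_v\E\mu_0(T_v)\leq 4m^3\bar\rho .
\end{equation}

\subsection{Early and late increments}

Consider the event
\[
A=\Big\{\max_{1\leq s\leq t}\Psi(d_s)\leq a,\quad\max_vO_v\leq\lambda,\quad\max_{0\leq s\leq t}\mu_s(V)\leq m^2\Big\}.
\]
By \eqref{eq:forward}, its third condition fails with probability at most $4m^{-2}\bar\rho$.

Our first lemma says that little happens at a vertex while its proxy is small. It resembles the upper bound for the proxy in \cite{BT}, with the strong Markov property in the role of Kahane's inequality.

\begin{lemma}\label{lm:early}
The probability that $A$ occurs and $O_v(0,\sigma_v(2\theta)-1)>6a$ for some $v\in V$ is at most $32m^{-2}\bar\rho$.
\end{lemma}
\begin{proof}
Fix $v$ and let $\nu$ be the first time $s$ with $O_v(0,s)>2a$. Suppose that $A$ occurs and $O_v(0,\sigma_v(2\theta)-1)>6a$. Then $\nu<\sigma_v(2\theta)$, so $\nu\leq t$ and $\rho_v(Z_\nu)\leq 2\theta$. Moreover $O_v(0,\nu)\leq 2a+N_v(d_\nu)\leq 4a$, so $O_v(\nu,t)>2a$. By the strong Markov property and two applications of Lemma \ref{lm:proxy}(b),
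\[
\p{\nu\leq t,\ \rho_v(Z_\nu)\leq2\theta,\ O_v(\nu,t)>2a}\leq 8\theta\,\p{O_v>2a}\leq 32\theta\,\E\rho_v(Z_0).
\]
We finish by summing over $v$.
\end{proof}

Once a vertex has become visible, its coordinate can be treated as an ordinary real martingale. Let $Q_s=\sum_{r=1}^s\E(\Psi(d_r)^2\mid\F_{r-1})$.

\begin{lemma}\label{lm:late}
The probability that $|M_t(v)-M_{\tau_v}(v)|>a$ for some visible $v\neq o$ is at most
\[
\p{Q_t>m^{-7}\lambda^2}+16m^{-2}\bar\rho .
\]
\end{lemma}
\begin{proof}
Put $b=m^{-7}\lambda^2$ and
\[
L_v=\sum_{s=1}^td_s(v)\,\1_{\{\tau_v<s,\ Q_s\leq b\}} .
\]
The indicators are predictable and $|d_s(v)|\leq2\Psi(d_s)$, so $\E L_v^2\leq 4b\,\p{\tau_v\leq t}$. By Chebyshev's inequality and \eqref{eq:visible},
\[
\sum_{v\neq o}\p{|L_v|>a}\leq 4ba^{-2}\cdot4m^3\bar\rho=16m^{-2}\bar\rho .
\]
On $\{Q_t\leq b\}$ we have $L_v=M_t(v)-M_{\tau_v}(v)$ for every visible $v\neq o$.
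\end{proof}

\subsection{Forward and backward bounds for the proxy}

What remains is the period in which a vertex is already active but its relevant child is not yet visible. We shall sort vertices by two dyadic levels: the level $y$ which $\mu_s(T_v)$ reaches during that period, and the level $Y$ which it reaches by time $t$. Let
\[
\D=\{2\theta,4\theta,8\theta,\ldots,m^2\},\qquad |\D|=4h .
\]

Going forwards in time, a rise from $y$ to $Y$ has probability of order at most $y/Y$. We can therefore afford to give the corresponding vertices the weight $Y/y$. Define the nondecreasing function $g(x)=\min\{x,\lambda\}^2\1_{\{x>a\}}$ for $x\geq0$, and let
\[
W=\sum_{v\in V}\ \sum_{\substack{y,Y\in\D\\ y\leq Y}}\frac{Y}{y}\ g\big(O_v(0,\sigma_v(2y)-1)\big)\,\1_{\{\sigma_v(Y)\leq t\}} .
\]

\begin{lemma}\label{lm:forward}
We have $\E W\leq 2^7h^2\sum_v\E g(O_v)$.
\end{lemma}
\begin{proof}
Fix $v,y,Y$. The process $H_s=g(O_v(0,s))$ is adapted to $(\F_s)$, nondecreasing and starts from $0$. We have
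\[
g\big(O_v(0,\sigma_v(2y)-1)\big)=\sum_{s=1}^t(H_s-H_{s-1})\,\1_{\{s<\sigma_v(2y)\}} .
\]
On the event $\{s<\sigma_v(2y)\}\in\F_s$,
\[
\p{\sigma_v(Y)\leq t\mid\F_s}\leq\frac{8y}{Y}.
\]
This is trivial for $Y=y$. For $Y\geq2y$ it follows from \eqref{eq:forward}, since $\mu_r(T_v)\leq2y\leq Y$ for all $r\leq s$. Consequently, the term of $W$ indexed by $v,y,Y$ has expectation at most $8\,\E H_t=8\,\E g(O_v)$. There are at most $16h^2$ pairs $(y,Y)$.
\end{proof}

Going backwards in time, the branch is known in advance, and a total mass of order $Y$ can be split into only about $Y/y$ disjoint pieces of size $y$. To make this precise, for $v<w$ let
\[
S_{v,w}=T_v\setminus T_{v'},\qquad\text{where $v'$ is the child of $v$ with $v'\leq w$}.
\]
For fixed $w$ these sets are pairwise disjoint. Given $u\leq w$ and $y\leq Y$ in $\D$, let $C(u,w,y,Y)$ be the number of vertices $v$ with $u\leq v<w$ for which some time $0\leq s\leq t$ satisfies
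\begin{equation}\label{eq:count}
\mu_s(S_{v,w})>\frac y2,\qquad\mu_s(T_u)\leq2Y,\qquad\max_{s\leq r\leq t}\mu_r(T_w)>\theta .
\end{equation}
The next lemma is the only step in the proof of Proposition \ref{prop:tree} that uses reversibility.

\begin{lemma}\label{lm:backward}
With probability at least $1-64m^{-2}\bar\rho$, we have
\[
C(u,w,y,Y)\leq 256\,h\,\frac Yy
\]
simultaneously for all $u\leq w$ in $V$ and all $y\leq Y$ in $\D$.
\end{lemma}
\begin{proof}
Fix $u,w,y,Y$ and write $C=C(u,w,y,Y)$. Let $c_s$ be the number of vertices $v$, $u\leq v<w$, for which $s$ is the largest time satisfying \eqref{eq:count}. Then $c_s$ is $\G_s$-measurable and $C=\sum_sc_s$.

The sets $S_{v,w}$ with $u\leq v<w$ are disjoint subsets of $T_u$, and $\mu_s(T_u)\leq2Y$ whenever $c_s>0$. So on $\{c_s>0\}$, inequality \eqref{eq:backward} gives
\[
\E\Big(\sum_{r\leq s}c_r\ \Big|\ \G_s\Big)\leq\sum_{u\leq v<w}\PP\Big(\max_{r\leq s}\mu_r(S_{v,w})>\frac y2\ \Big|\ \G_s\Big)\leq\frac{8\mu_s(T_u)}{y}\leq\frac{16Y}{y}.
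\]
By the last condition in \eqref{eq:count}, $C>0$ implies that $w$ is visible. Lemma \ref{lm:energy} with $\kappa=16Y/y$ and $n=8h$ thus yields
\[
\p{C>256hY/y}\leq m^{-8}\,\p{\tau_w\leq t}.
\]
A leaf is never visible, and for any other $w$ there are at most $m$ choices of $u$. Summing over $u,w,y,Y$ and using \eqref{eq:visible}, we bound the probability of failure by
\[
m^{-8}\cdot m\cdot16h^2\cdot4m^3\bar\rho\leq64m^{-2}\bar\rho . \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:tree}}

Suppose that $A$ occurs, that the exceptional events of Lemmas \ref{lm:early}, \ref{lm:late} and \ref{lm:backward} do not occur, and that $W\leq2^{-13}h^{-3}\lambda^2$. We claim that $\Psi(M_t)\leq10\lambda$.

Take a path $o=v_0,v_1,\ldots,v_j$ going down from the root, so that $j\leq m$. For $0\leq i<j$ put
\[
t_i=\tau_{v_{i+1}}\in\{0,\ldots,t+1\},\qquad\xi_i=O_{v_i}(0,t_i-1).
\]
Split $M_t(v_{i+1})$ into the increments before time $t_i$, at time $t_i$ and after time $t_i$, omitting any part which is empty. The first part is at most $\xi_i$ in absolute value. The second is at most $2a$ by the definition of $A$, and the third is at most $a$ by Lemma \ref{lm:late}. With $I=\{i:\ \xi_i>6a\}$ we obtain
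\begin{equation}\label{eq:split}
\Big|\sum_{i=0}^{j-1}M_t(v_{i+1})\Big|\leq\sum_{i=0}^{j-1}(\xi_i+3a)\leq9\lambda+\sum_{i\in I}\xi_i .
\end{equation}

Let $i\in I$. By Lemma \ref{lm:early} we have $\sigma_{v_i}(2\theta)<t_i$. So we may define
\[
y_i=\max\{y\in\D:\ \sigma_{v_i}(y)<t_i\},\qquad Y_i=\max\{Y\in\D:\ \sigma_{v_i}(Y)\leq t\},
\]
and then $y_i\leq Y_i$. On $A$ we have $\sigma_{v_i}(m^2)=t+1$, so $Y_i<m^2$, and maximality gives
\begin{equation}\label{eq:maximal}
\sigma_{v_i}(2y_i)\geq t_i,\qquad\sigma_{v_i}(2Y_i)=t+1 .
\end{equation}
In particular $a<\xi_i\leq O_{v_i}(0,\sigma_{v_i}(2y_i)-1)\leq\lambda$. As the vertices $v_i$ are distinct, it follows that
\begin{equation}\label{eq:first}
\sum_{i\in I}\frac{Y_i}{y_i}\,\xi_i^2\leq W .
\end{equation}

Next, fix a pair $(y,Y)$ and suppose that the indices $i\in I$ with $(y_i,Y_i)=(y,Y)$ are $i_1<\ldots<i_k$, where $k\geq1$. Put $u=v_{i_1}$ and $w=v_{i_k}$. The vertex $w$ is visible, because $\tau_w\leq\sigma_w(Y)\leq t$. For $i\in\{i_1,\ldots,i_{k-1}\}$ consider the time $s=\sigma_{v_i}(y)$. It satisfies
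\[
s<t_i=\tau_{v_{i+1}}\leq\tau_w\leq t .
\]
This gives the third condition in \eqref{eq:count}. It also gives $\mu_s(T_{v_{i+1}})\leq\theta\leq y/2$, and since $\mu_s(T_{v_i})>y$, the first condition holds for $v=v_i$. The second condition follows from \eqref{eq:maximal} applied to $i_1$. Hence $k-1\leq C(u,w,y,Y)$, and Lemma \ref{lm:backward} shows that $k\leq257hY/y$. Summing over all pairs $(y,Y)$,
\begin{equation}\label{eq:second}
\sum_{i\in I}\frac{y_i}{Y_i}\leq16h^2\cdot257h\leq2^{13}h^3 .
\end{equation}
By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality, $\sum_{i\in I}\xi_i\leq(2^{13}h^3W)^{1/2}\leq\lambda$. Together with \eqref{eq:split} this proves the claim.

We now add up the probabilities of the excluded events, using Markov's inequality and Lemma \ref{lm:forward} for $W$. For every $\lambda>0$ we get
\begin{align*}
\p{\Psi(M_t)>10\lambda}\leq{}&\PP\Big(\max_{s\leq t}\Psi(d_s)>\frac\lambda m\Big)+\p{Q_t>m^{-7}\lambda^2}+\PP\Big(\max_vO_v>\lambda\Big)\\
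&+116\,m^{-2}\bar\rho+2^{20}h^5\lambda^{-2}\sum_v\E g(O_v).
\end{align*}
Integrate this against $\lambda\,\dd\lambda$ over $(0,\infty)$, and write $B=\E\Psi(M_1)^2$. By stationarity, the first two terms contribute at most $\frac12m^2tB+\frac12m^7tB\leq m^7tB$. The third contributes at most $R/2$, and the fourth at most $232R$ by Lemma \ref{lm:proxy}(c). For the last term we use that, for $x\geq0$,
\[
\int_0^\infty g(x)\,\frac{\dd\lambda}{\lambda}=\int_0^{mx}\min\{x,\lambda\}^2\,\frac{\dd\lambda}{\lambda}=\Big(\frac12+\ln m\Big)x^2\leq2hx^2 ,
\]
so that it contributes at most $2^{21}h^6R$. Therefore
\[
\E\Psi(M_t)^2=200\int_0^\infty\lambda\,\p{\Psi(M_t)>10\lambda}\dd\lambda\leq200\,(2^{21}h^6+233)R+200\,m^7tB ,
\]
and the proposition follows from \eqref{eq:R}. \hfill$\square$

\subsection{Construction of the space}

Given $\alpha$, fix $m=2^h$ so large that
\begin{equation}\label{eq:m}
m^{2\alpha}\geq2^{34}h^6 .
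\end{equation}
Let $\mathbb{T}$ be the set of all finite words in the letters $-1$ and $1$, including the empty word $\emptyset$. We write $|u|$ for the length of a word and $uv$ for concatenation. For $x\colon\mathbb{T}\to\R$, $u\in\mathbb{T}$ and $\eta\in\{-1,1\}^r$ put
\[
\langle x;u,\eta\rangle=\sum_{k=1}^r\eta_k\,x(u\eta_1\ldots\eta_{k-1}),\qquad
\|x\|_{u,r}=\max_{\eta\in\{-1,1\}^r}|\langle x;u,\eta\rangle| .
\]
Then define
\[
[x]_r^2=\sum_{u:\ r\text{ divides }|u|}\|x\|_{u,r}^2,\qquad\|x\|^2=\sum_{l=0}^\infty m^{-2\alpha l}\,[x]_{m^l}^2 ,
\]
and let $E=\{x:\ \|x\|<\infty\}$. Note that $[x]_1$ is the norm of $\ell_2(\mathbb{T})$ and that each functional $\langle\,\cdot\,;u,\eta\rangle$ involves finitely many coordinates. Hence $E$ is isometric to a closed subspace of an $\ell_2$-sum of countably many finite-dimensional spaces. In particular, it is a separable reflexive Banach space.

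\begin{proof}[Proof of (i)]
Let $M$ be an $E$-valued additive martingale. Fix $r=m^l$ and a word $u$ whose length is divisible by $mr$. Consider the tree
\[
V=\{u\omega:\ \omega\in\{-1,1\}^{ir},\ 0\leq i\leq m\}
\]
with root $u$, in which the children of a vertex $v$ that is not a leaf are the words $v\eta$, $\eta\in\{-1,1\}^r$. Map $x\in E$ linearly to $\tilde x\in\R^{V\setminus\{u\}}$ by setting $\tilde x(v\eta)=\langle x;v,\eta\rangle$. Then $N_v(\tilde x)=\|x\|_{v,r}$ for each $v$ that is not a leaf.

The sum of $\tilde x$ along the path from $u$ to $u\omega$ equals $\langle x;u,\omega\rangle$. If $|\omega|<mr$, this number is the average of $\langle x;u,\omega\omega'\rangle$ over all $\omega'$ of length $mr-|\omega|$. Hence $\Psi(\tilde x)=\|x\|_{u,mr}$.

Apply Proposition \ref{prop:tree} to the additive martingale $\tilde M$ and sum over $u$. Every word of length divisible by $r$ is a non-leaf vertex of exactly one of the trees $V$, so
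\[
\E[M_t]_{mr}^2\leq2^{33}h^6\,\E[M_t]_r^2+200\,m^7t\,\E[M_1]_{mr}^2 .
\]
Put $a_l=m^{-2\alpha l}\E[M_t]_{m^l}^2$ and $b_l=m^{-2\alpha l}\E[M_1]_{m^l}^2$. By \eqref{eq:m},
\[
a_{l+1}\leq\tfrac12a_l+200\,m^7t\,b_{l+1},\qquad l\geq0 ,
\]
while $a_0=tb_0$ by orthogonality of martingale differences in $\ell_2(\mathbb{T})$. The series $\sum_la_l=\E\|M_t\|^2$ converges, because $M_t$ takes finitely many values in $E$. Summing over $l$ gives
\[
\E\|M_t\|^2\leq\tfrac12\E\|M_t\|^2+200\,m^7t\,\E\|M_1\|^2 ,
\]
which is (i) with $K=400m^7$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $e_v$ be the indicator function of a word $v$. For each $r$, among the words $u$ of length divisible by $r$ there is exactly one with $\|e_v\|_{u,r}\neq0$, and for it $\|e_v\|_{u,r}=1$. Hence $\|e_v\|^2=\sum_lm^{-2\alpha l}\leq2$. Take independent random signs $\varepsilon_1,\varepsilon_2,\ldots$ and define the dyadic martingale
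\[
f_n=\sum_{k=1}^n\varepsilon_k\,e_{\varepsilon_1\ldots\varepsilon_{k-1}} .
\]
Its differences have norm at most $\sqrt2$, and $\langle f_n;\emptyset,\varepsilon_1\ldots\varepsilon_n\rangle=n$. For $n=m^l$ we conclude that $\|f_n\|\geq n^{-\alpha}\|f_n\|_{\emptyset,n}\geq n^{1-\alpha}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Choose $0<\alpha<1-1/q$ and let $E$ be the space from Theorem \ref{thm:mart}. Since $(1-\alpha)q>1$, the martingale in part (ii) violates \eqref{eq:mtype} for every constant $C$. By Pisier's theorem, $E$ has no equivalent $q$-smooth norm.

To verify Markov type, fix a stationary reversible chain and $t\geq1$. For $\varphi\colon\Omega^2\to E$ let
\[
S\varphi=\sum_{s=1}^t\Big(\varphi(Z_{s-1},Z_s)-\E\big(\varphi(Z_{s-1},Z_s)\mid Z_{s-1}\big)\Big).
\]
This is the value at time $t$ of an additive martingale. Write $\|\cdot\|_p$ for the norm of $E$-valued $L_p$, where $\Omega^2$ carries the law of $(Z_0,Z_1)$. The triangle inequality and Theorem \ref{thm:mart}(i) give
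\[
\|S\varphi\|_1\leq2t\,\|\varphi\|_1,\qquad\|S\varphi\|_2\leq2\sqrt{Kt}\,\|\varphi\|_2 .
\]
The Marcinkiewicz interpolation theorem holds for functions with values in any Banach space, so
\begin{equation}\label{eq:interp}
\|S\varphi\|_p\leq C_{p,K}\,t^{1/p}\,\|\varphi\|_p,\qquad1\leq p\leq2 .
\end{equation}

Given $f\colon\Omega\to E$, take $\varphi(z,z')=f(z')-f(z)$. Then $S\varphi=\sum_{s=1}^td(Z_{s-1},Z_s)$ with $d(z,z')=f(z')-Pf(z)$. As in \cite{LZ,NPSS}, we use the identity
\[
f(Z_{s+1})-f(Z_{s-1})=d(Z_s,Z_{s+1})-d(Z_s,Z_{s-1}).
\]
Summing it over $1\leq s\leq t$ and rearranging, we find
\begin{align*}
2\big(f(Z_t)-f(Z_0)\big)={}&\sum_{s=1}^td(Z_s,Z_{s+1})-\sum_{s=1}^td(Z_s,Z_{s-1})\\
&-\varphi(Z_t,Z_{t+1})+\varphi(Z_0,Z_1).
\end{align*}
Both sums have the law of $S\varphi$, the first by stationarity and the second by reversibility. Therefore, by \eqref{eq:interp},
\[
\|f(Z_t)-f(Z_0)\|_p\leq\|S\varphi\|_p+\|\varphi\|_p\leq(C_{p,K}+1)\,t^{1/p}\,\|f(Z_1)-f(Z_0)\|_p .
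\]
Thus $E$ has Markov type $p$ for every $1\leq p\leq2$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{Ball} K. Ball, Markov chains, Riesz transforms and Lipschitz maps, \emph{Geom. Funct. Anal.} 2 (1992), 137--172.

\bibitem{Ball2} K. Ball, The Ribe programme, S\'eminaire Bourbaki, \emph{Ast\'erisque} 352 (2013), 147--159.

\bibitem{BT} W. Bednorz and T. Tkocz, Stochastic dominance and weak concentration for sums of independent symmetric random vectors, arXiv:1802.06954 (2018).

\bibitem{DLP} J. Ding, J. R. Lee and Y. Peres, Markov type and threshold embeddings, \emph{Geom. Funct. Anal.} 23 (2013), 1207--1229.

\bibitem{Gar} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on Recent Progress}, Benjamin, 1973.

\bibitem{IHV} P. Ivanisvili, R. van Handel and A. Volberg, Rademacher type and Enflo type coincide, \emph{Ann. of Math.} 192 (2020), 665--678.

\bibitem{Jam1} R. C. James, A separable somewhat reflexive Banach space with nonseparable dual, \emph{Bull. Amer. Math. Soc.} 80 (1974), 738--743.

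\bibitem{Jam2} R. C. James, Nonreflexive spaces of type 2, \emph{Israel J. Math.} 30 (1978), 1--13.

\bibitem{LNP} J. R. Lee, A. Naor and Y. Peres, Trees and Markov convexity, \emph{Geom. Funct. Anal.} 18 (2009), 1609--1659.

\bibitem{LZ} T. J. Lyons and W. A. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988), 249--271.

\bibitem{MN} M. Mendel and A. Naor, Markov convexity and local rigidity of distorted metrics, \emph{J. Eur. Math. Soc.} 15 (2013), 287--337.

\bibitem{Naor} A. Naor, An introduction to the Ribe program, \emph{Jpn. J. Math.} 7 (2012), 167--233.

\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces, \emph{Duke Math. J.} 134 (2006), 165--197.

\bibitem{NS} A. Naor and G. Schechtman, Remarks on non linear type and Pisier's inequality, \emph{J. Reine Angew. Math.} 552 (2002), 213--236.

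\bibitem{Pis} G. Pisier, Martingales with values in uniformly convex spaces, \emph{Israel J. Math.} 20 (1975), 326--350.

\bibitem{PX} G. Pisier and Q. Xu, Random series in the real interpolation spaces between the spaces $v_p$, in \emph{Geometrical Aspects of Functional Analysis (1985/86)}, Lecture Notes in Math. 1267, Springer, 1987, 185--209.

\end{thebibliography}

\end{document}
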